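\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\theta}{\vartheta}

\title{A Balance Law with a Conservative Non Local Source:\\
Large Data Decay for the Euler--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the one dimensional Euler--Poisson system for electrons, without damping, with adiabatic exponent $5/3\le\gamma\le3$. We prove that every entropy solution of finite energy converges locally to the neutral state as $t\to+\infty$ and satisfies an integrated decay estimate. The data may be arbitrarily large and may contain shocks and vacuum. As an application, we obtain nonlinear geostrophic adjustment for rotating shallow water with uniform potential vorticity.

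\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35L65, 35B40, 35Q35, 76N15

\medskip
\noindent\textit{Key words and phrases:} Systems of Balance Laws, Non Local Sources, Euler--Poisson System, Local Energy Decay.
\end{abstract}

\section{Introduction}

We study the large time behavior of the system of balance laws
\begin{equation}\label{eq:EP}
\left\{
\begin{array}{l}
\partial_t\rho+\partial_x(\rho u)=0\\
\partial_t(\rho u)+\partial_x\left(\rho u^2+p(\rho)\right)=\rho E\\
\partial_xE=\rho-1
\end{array}
\right.
\end{equation}
on the real line. It describes electrons moving on a uniform background of ions, and also a rotating layer of shallow water. The field $E$ is the square integrable primitive of $\rho-1$, so that \eqref{eq:EP} has the form $\partial_tU+\partial_xf(U)=G(U)$ with a non local $G$.

Colombo and Guerra~\cite{CG1} proved that systems of this form are well posed for small times and small total variation, when $G$ is Lipschitz in $L^1$ and bounded in $BV$. In~\cite{CG2} they reached all times by assuming that $G$ is dissipative. This leaves the question of what large solutions do, for large times, when the source conserves energy. We answer it for \eqref{eq:EP}, a basic example of such a source, which is not even bounded in $L^1$.

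Large weak solutions of Euler--Poisson systems have long been known to exist, see~\cite{MN,PRV}. The proofs of their convergence to equilibrium, see~\cite{HLYY,HPY}, rely on a friction term $-\rho u$. Without friction, the decay results we know of concern small classical solutions. Guo, Han and Zhang~\cite{GHZ} showed that small, smooth and localized solutions of \eqref{eq:EP} with $\gamma=3$ are global and disperse; see~\cite{CQX} for $\gamma=2$. Maeda and Mizumachi~\cite{MM} obtained integrated local decay for the ion model, assuming that the solution remains small and classical. In general, however, classical solutions break down~\cite{CQX}.

No smallness, regularity, symmetry or weighted decay is required below. The proof combines two facts.
\begin{enumerate}[{\it i)}]
\item Shocks and vacuum cannot keep occurring without dissipating energy. As a result, the conservation law for $(\rho-1)u$, which holds for classical solutions, fails only by a finite total amount.
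\item This approximate law forces energy to leave every bounded set, whatever the size of the solution.
\end{enumerate}

To state the result, we assume throughout that
\begin{description}
\item[(P)] $p(\rho)=\kappa\rho^\gamma$ with $5/3\le\gamma\le3$.
\end{description}
This range includes the exponents $3$, $2$, $5/3$ of a gas with one, two or three degrees of freedom. Set
\[
\theta=\frac{\gamma-1}2\in[1/3,1],\qquad
\lambda=\frac{1-\theta}{2\theta}\in[0,1].
\]
After a dilation of $x$, $u$ and $E$ we have $\kappa=\theta^2/\gamma$. The Riemann invariants are then $w=u+\rho^\theta$ and $z=u-\rho^\theta$, with the convention $u=0$ where $\rho=0$. The energy density is
\[
e=\tfrac12\rho u^2+\Pi(\rho)+\tfrac12E^2,\qquad
\Pi(\rho)=\frac{\kappa}{\gamma-1}\left(\rho^\gamma-1-\gamma(\rho-1)\right).
\]
Following~\cite{LPT}, let $\chi(\xi)=c_\lambda\left((w-\xi)(\xi-z)\right)^\lambda$ for $z<\xi<w$ and $\chi(\xi)=0$ otherwise, where $c_\lambda$ is such that $\int\chi\,d\xi=\rho$. The weak entropy pairs are
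\[
\eta_g=\int g\,\chi\,d\xi,\qquad q_g=\int g\,a\,\chi\,d\xi,\qquad
a(\xi)=\theta\xi+(1-\theta)u .
\]

An \emph{entropy solution with energy at most $\En$} is a triple $(\rho,u,E)$ on $\left]0,+\infty\right[\times\R$, with $\rho\ge0$ and $\partial_xE=\rho-1$, such that
\begin{description}
\item[(S1)] $\rho$ and $u$ are bounded on $[t_1,t_2]\times\R$ whenever $0<t_1<t_2$;
\item[(S2)] $\int_\R e(t,x)\,dx\le\En$ for a.e.~$t$;
\item[(S3)] for every smooth convex $g$, in the sense of distributions,
\begin{equation}\label{eq:ent}
\partial_t\eta_g+\partial_xq_g\le E\,\eta_{g'} .
\end{equation}
\end{description}
The choices $g=\pm1,\pm\xi$ give the first two equations in \eqref{eq:EP}. We take $(\rho,\rho u)$ weakly continuous in time.

Fact {\it i)} rests on the following rigidity property, proved in Section~\ref{sec:Tech}.

\begin{proposition}\label{prop:rigid}
Let $(\rho,u,E)$ be bounded on $\R^2$, with $\rho\ge0$, $\partial_xE=\rho-1$ and $\partial_tE=-\rho u$. Assume that equality holds in \eqref{eq:ent}. Then $\rho$ and $u$ are locally Lipschitz and $\rho>0$ everywhere. If $\inf\rho>0$, they are globally Lipschitz.
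\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let \textbf{\upshape(P)} hold and let $\En>0$. Every datum $(\rho_o,u_o,E_o)$ with $\rho_o\ge0$, $E_o'=\rho_o-1$ and $\int e\,dx\le\En$ is attained, in the sense of distributions for $(\rho,\rho u)$, by an entropy solution with energy at most $\En$. There is a constant $C=C(\gamma,\En)$ such that \emph{every} entropy solution with energy at most $\En$ has the properties:
\begin{enumerate}[(1)]
\item\label{it:1} $|u|+\rho^\theta\le C\,(1+1/t)$;
\item\label{it:2} the set $\{(t,x)\colon t>0,\ \rho(t,x)<1/C\}$ has measure at most $C$;
\item\label{it:3} $\displaystyle\sup_{b\in\R}\int_0^{+\infty}\!\!\int_b^{b+1}\Pi(\rho)\,dx\,dt\le C$;
\item\label{it:4} for every $R>0$,
\[
\lim_{t\to+\infty}\int_{-R}^{R}\left(\tfrac12\rho u^2+\Pi(\rho)+\tfrac12E^2\right)(t,x)\,dx=0\,;
\]
\item\label{it:5} for any $t_n\to+\infty$ and any $x_n\in\R$, a subsequence of the translates $(\rho,u,E)(t_n+\cdot,x_n+\cdot)$ converges in $L^1_{loc}(\R^2)$ to a Lipschitz solution of \eqref{eq:EP} with $\rho\ge1/C$.
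\end{enumerate}
\end{theorem}

The difficulty in {\it i)} is that $u$ is not a weak entropy, so that \eqref{eq:ent} gives no direct control of it. We apply $(-\partial_\xi^2)^\lambda$ to $\chi$. By a formula of Getoor~\cite{Getoor}, this produces a non negative density of \emph{holes}, located outside $\left]z,w\right[$, which obeys a kinetic equation of its own. The difficulty in {\it ii)} is that the flux of $(\rho-1)u$ has no sign. We show that its negative part comes from time frequencies below the plasma frequency, and that these can be treated perturbatively on large space scales.

To our knowledge, these two arguments are new. They are combined with several known tools.
\begin{itemize}
\item De Giorgi's iteration was used for scalar conservation laws by Silvestre~\cite{Silvestre} and for $\gamma=3$ by Golding~\cite{Golding}. Here it is driven by Varadhan's interaction identity, see~\cite{GP}.
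\item Lemma~\ref{lem:Liouville} is a version of the Liouville theorem of Ancona, Marconi and Talamini~\cite{AMT}, and borrows their idea of non crossing.
\item Lower bounds on the density were derived from one sided bounds on the Riemann invariants by Chen~\cite{Chen}.
\item Virial functionals are a standard route to local decay, see~\cite{KMM}. The density $(\rho-1)u$ is the one used in~\cite{MM}.
\end{itemize}

The next section gives two applications and describes the limits of the result. All the main proofs are in Section~\ref{sec:Tech}.

\section{Applications and Remarks}

\subsection{Undamped Plasma Oscillations}

By (\ref{it:4}), the only time periodic entropy solution of \eqref{eq:EP} with finite energy is $(1,0,0)$. Thus there are no breathers, of any amplitude. By (\ref{it:3}), the density perturbation also leaves, on average, every region that grows sublinearly:
\[
\frac1T\int_0^T\!\!\int_{-R}^R\Pi(\rho)\,dx\,dt\le 2C\,\frac{R+1}{T}.
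\]
The interval $[-R,R]$ in (\ref{it:4}) cannot be replaced by $\R$, since the solutions in~\cite{GHZ} conserve energy. Finite energy is also needed, as the oscillation $(\rho,u,E)=(1,\sin t,\cos t)$ shows.

\subsection{Geostrophic Adjustment}

In suitable units, the one dimensional rotating shallow water equations read
\begin{equation}\label{eq:RSW}
\left\{
\begin{array}{l}
\partial_t\rho+\partial_x(\rho u)=0\\
\partial_t(\rho u)+\partial_x\left(\rho u^2+\rho^2/8\right)=\rho v\\
\partial_t(\rho v)+\partial_x(\rho uv)=-\rho u ,
\end{array}
\right.
\end{equation}
where $\rho$ is the depth and $v$ the transverse velocity. Rossby's adjustment problem~\cite{Rossby} asks whether the flow tends locally to the steady state with the same potential vorticity $(1+\partial_xv)/\rho$. See~\cite{ZMP} for the nonlinear problem and~\cite{BLZ} for simulations with bores. For uniform potential vorticity the steady state is the state of rest, and the answer is positive at any amplitude, with bores and dry regions allowed.

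\begin{corollary}
Let $(\rho,u,v)$ be a weak solution of \eqref{eq:RSW}, bounded for bounded times, which satisfies \eqref{eq:ent} up to $t=0$, with $\gamma=2$ and $E=v$. Assume that its datum satisfies $1+v_o'=\rho_o$ and $\rho_o-1,\ \sqrt{\rho_o}\,u_o,\ v_o\in L^2(\R)$. Then, for every $R$,
\[
\lim_{t\to+\infty}\int_{-R}^R\left((\rho-1)^2+\rho u^2+\rho v^2\right)dx=0 .
\]
\end{corollary}

\begin{proof}
The function $E=v_o-\int_0^t\rho u\,dt'$ is locally Lipschitz and $\partial_xE=\rho-1$. The difference $d=v-E$ solves $\partial_t(\rho d)+\partial_x(\rho ud)=0$ with zero datum. In the mass coordinate of \S\,\ref{sub:source} this reads $\partial_td=0$, so $\rho v=\rho E$. The local energy inequality gives \textbf{(S2)}, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Limits of the Result}

Uniqueness of entropy solutions is neither used nor claimed. For $\gamma<5/3$ the density of holes is no longer a measure, and the present proof fails. We do not treat $\gamma>3$ or a non constant background. We also do not prove that the limits in (\ref{it:5}) are trivial when $x_n$ is unbounded.

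\section{Technical Proofs}\label{sec:Tech}

Below, $Q_r(P)$ is the open square with center $P$ and side $2r$, and $c_\pm=u\pm\theta\rho^\theta$ are the characteristic speeds. The constants $c,C>0$ may depend on $\gamma$, on $\En$ and on the parameters $M,\delta$ introduced below. The symmetry $(x,u,E)\mapsto(-x,-u,-E)$ exchanges $w$ and $-z$, so every statement on $w$ has a counterpart for $z$.

\subsection{Convective Part}

In this paragraph $E$ is an arbitrary force. A \emph{local solution} on an open set is a triple that satisfies \eqref{eq:ent} there, with $|u|+\rho^\theta\le M$ and $|E|\le M$. As in~\cite{LPT}, \eqref{eq:ent} means that
\begin{equation}\label{eq:kin}
\partial_t\chi+\partial_x(a\chi)+E\,\partial_\xi\chi=-\partial_\xi^2m
\end{equation}
for a measure $m\ge0$ supported in $|\xi|\le M$. The \emph{dissipation} $\mu$ is the projection of $m$ on the $(t,x)$ plane. Taking $g=\xi^2/2$ shows that $\mu$ is locally bounded in terms of $M$. The solution is \emph{conservative} if $\mu=0$.

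For $r\le1$, the rescaled triple $(\rho,u,rE)(P+r\,\cdot)$ is again a local solution. Its dissipation in $Q_1(0)$ is $\mu(Q_r(P))/r$.

We quote the following from~\cite{DiPerna,LPS,LPT}. In (b), the usual hypothesis of compactness in $H^{-1}_{loc}$ follows from Murat's lemma.

\begin{proposition}\label{prop:cc}
(a) For $E=0$ and bounded data $\rho_o\ge0$, $u_o$, there is a global solution of \eqref{eq:ent}, the inequalities holding up to $t=0$, with $|u|+\rho^\theta\le\sup\,(|u_o|+\rho_o^\theta)$.

(b) Let $(\rho_n,u_n)$ be uniformly bounded on an open set. Assume that, for every smooth $g$, the distributions $\partial_t\eta_g+\partial_xq_g$ are locally bounded as measures, uniformly in $n$. Then a subsequence of $(\rho_n,\rho_nu_n)$ converges a.e.
\end{proposition}

Hence any sequence of local solutions with the same $M$ has a subsequence converging to a local solution, with $(\rho,\rho u)$ converging a.e.\ and $E$, $\mu$ converging weakly.

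We often use \emph{finite propagation}, in the following form. Let $\eta\ge0$ be bounded, with $c_1\eta\le q\le c_2\eta$ and $\partial_t\eta+\partial_xq\le f$. Let $\eta$ vanish near $\{t_0\}\times[x_1,x_2]$. Then the integral of $\eta$ on a.e.\ time section of the triangle
\[
\{t>t_0,\quad x_1+c_2(t-t_0)<x<x_2+c_1(t-t_0)\}
\]
is at most the integral of $|f|$ on the part of the triangle below that section.

\begin{lemma}\label{lem:int}
For $j=1,2$, let $\eta_j,q_j\in L^1\cap L^\infty(\R^2)$ with $\eta_j\ge0$, and let $\nu_j=\partial_t\eta_j+\partial_xq_j$ be a finite measure. Then
\[
\iint(\eta_1q_2-\eta_2q_1)\,dx\,dt\le2\,\|\nu_1\|\,\|\nu_2\|,
\qquad \|\nu_j\|=2\,\|\nu_j^+\| .
\]
\end{lemma}

\begin{proof}
The equality holds because $\nu_j$ has zero total mass. For the inequality we may mollify. The time derivative of $\iint_{x<x'}\eta_1(x)\eta_2(x')$ equals
\[
\int(\eta_1q_2-\eta_2q_1)\,dx+\iint_{x<x'}\left(\nu_1(x)\eta_2(x')+\eta_1(x)\nu_2(x')\right).
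\]
Integrate in time and use $\|\eta_j(t)\|_{L^1}\le\|\nu_j\|$.
\end{proof}

We now introduce the density of holes $H$ and its flux $J$:
\[
\D=\frac{(-\partial_\xi^2)^\lambda}{c_\lambda\,\Gamma(2\lambda+1)},\qquad
H=1-\D\chi,\qquad J=\xi-\D(a\chi).
\]

\begin{lemma}\label{lem:holes}
Let $|u|+\rho^\theta\le M$. Then $H$ is a non negative measure in $\xi$. It vanishes on $\left]z,w\right[$, it satisfies $H\ge d\xi$ outside this interval, and $H(I)\le C|I|^{1-\lambda}$ for intervals with $0<|I|\le1$.

Moreover $J=VH$, where $V(\xi)$ lies between $u$ and $\xi$ and $V-a$ is non decreasing. If $\rho>0$, then
\begin{equation}\label{eq:J}
J=aH+(1-\theta)\,H([w,\xi])\,d\xi\qquad\mbox{on }\left[w,+\infty\right[ .
\end{equation}
\end{lemma}

\begin{proof}
If $\rho=0$, then $H=d\xi$ and $V=\xi$. Otherwise, a translation and a dilation of $\xi$ reduce the computation to $u=0$, $\rho=1$.

If $\lambda=0$, then $H=\one_{|\xi|>1}$ and $V=\xi$, and we are done. If $\lambda=1$, then $H=\one_{|\xi|>1}+\delta_{-1}+\delta_1$. If $0<\lambda<1$, Getoor's formula~\cite{Getoor} states that
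\[
(-\partial_\xi^2)^\lambda(1-\xi^2)_+^\lambda=\Gamma(2\lambda+1)\qquad\mbox{for }|\xi|<1 ,
\]
so that $H=0$ there. For $|\xi|>1$, the integral representation of $\D$ gives
\[
H(\xi)=1+c\int_{-1}^1\frac{(1-s^2)^\lambda}{|\xi-s|^{1+2\lambda}}\,ds\le1+C\,(|\xi|-1)^{-\lambda},
\]
and $H$ decreases with $|\xi|$. There is no singular part at $\pm1$, because the Fourier transform of $\D\chi$ is $O(|k|^{\lambda-1})$ at infinity. Undoing the dilation, we obtain the statements on $H$.

Let $0<\lambda\le1$. The Fourier transform gives $\int\D\chi=0$ and
\[
\D(\xi\chi)=\xi\,\D\chi+2\lambda\int_0^\xi\D\chi .
\]
Since $a=\theta\xi$ and $2\lambda\theta=1-\theta$, we get $J=aH+(1-\theta)\int_0^\xi H$, which is \eqref{eq:J}. Thus
\[
V-a=(1-\theta)\,H([1,\xi])/H(\xi)\qquad\mbox{for }\xi>1 ,
\]
while $V=a$ at $\pm1$ and $V$ is odd. Hence $V-a$ is non decreasing. Finally, $\int_0^{+\infty}\D\chi=0$ implies $H([1,\xi])\le\xi$, so that $0\le V\le\xi$ for $\xi\ge1$.
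\end{proof}

For $\phi\in C_c^\infty(\R)$ set
\[
H_\phi=\int\phi\,dH=\int\phi\,d\xi-\eta_{\D\phi},\qquad
J_\phi=\int\phi\,dJ=\int\xi\phi\,d\xi-q_{\D\phi}.
\]
By \eqref{eq:kin}, every local solution satisfies
\begin{equation}\label{eq:H}
\left|\partial_tH_\phi+\partial_xJ_\phi-E\,H_{\phi'}\right|\le C\,\|\phi\|_{C^4}\,\mu .
\end{equation}
If $\mu=0$ and $\phi$ also depends on $t$, then $\partial_tH_\phi+\partial_xJ_\phi=H_{\partial_t\phi+E\partial_\xi\phi}$.

For a compact interval $I$, let $I^\delta$ be its closed $\delta$--neighborhood and let
\[
B(I)=\left\{(t,x)\colon I\not\subset\left]z(t,x),w(t,x)\right[\,\right\}.
\]

\begin{lemma}\label{lem:DG}
For $\delta\in\left]0,1\right]$ there is $\epsilon>0$ such that every local solution on $Q_{2r}=Q_{2r}(P)$, $r\le1$, satisfies:
\begin{enumerate}[(a)]
\item if $I\subset[-M,M]$ and $|B(I^\delta)\cap Q_{2r}|\le\epsilon r^2$, then $|B(I)\cap Q_r|\le r\,\mu(Q_{2r})$;
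\item if $\mu=0$, $\rho\ge\delta$ and $|\{w>k\}\cap Q_{2r}|\le\epsilon r^2$, then $w\le k+\delta$ a.e.\ in $Q_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale to $r=1$. For (a), let $\delta_n=2^{-n}\delta$, $Q^n=Q_{1+2^{-n}}$ and $Y_n=|B(I^{\delta_n})\cap Q^n|$. Take a cutoff $\zeta_n$ supported in $Q^n$ and equal to $1$ on $Q^{n+1}$. Take a cutoff $\phi$ supported in $I^{\delta_n}$ and equal to $1$ on $I^{3\delta_n/4}$, and let $\psi=(\xi+M+1)\phi\ge0$.

The fields $\zeta_n(H_\phi,J_\phi)$ and $\zeta_n(H_\psi,J_\psi)$ vanish outside $B(I^{\delta_n})$, as do $H_{\phi'}$ and $H_{\psi'}$. By \eqref{eq:H}, the divergences of these fields have mass at most $C^{n+1}(Y_n+\mu(Q_2))$. By Lemma~\ref{lem:holes},
\begin{align*}
H_\phi J_\psi-H_\psi J_\phi
&=\frac12\iint(\xi-\xi')\left(V(\xi)-V(\xi')\right)\phi(\xi)\phi(\xi')\,dH\,dH\\
&\ge\frac\theta2\iint(\xi-\xi')^2\phi(\xi)\phi(\xi')\,dH\,dH .
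\end{align*}
At a point of $B(I^{\delta_{n+1}})$ there is an interval of length $\delta_n/4$ on which $\phi=1$ and $H\ge d\xi$. There, the last integral is at least $c\,\delta_n^4$. Lemma~\ref{lem:int} gives
\[
Y_{n+1}\le C^{n+1}\left(Y_n+\mu(Q_2)\right)^2 .
\]
If $Y_n>\mu(Q_2)$ for all $n$, then $Y_{n+1}\le4C^{n+1}Y_n^2$, and $Y_n\to0$ when $\epsilon$ is small. In any case, $|B(I)\cap Q_1|\le\inf Y_n\le\mu(Q_2)$.

For (b), let $k_n=k+\delta-\delta_n$ and $Y_n=|\{w>k_n\}\cap Q^n|$. Let $\phi$ vanish below $k_n$ and equal $1$ above $k_n+\delta_n/4$. Repeat the computation with $(\chi,a)$ in place of $(H,V)$. Since $\rho\ge\delta$, the double integral is at least $C^{-n-1}$ where $w>k_{n+1}$. Hence $Y_{n+1}\le C^{n+1}Y_n^2$ and $Y_n\to0$.
\end{proof}

\subsection{Source Part}\label{sub:source}

Consider an entropy solution with energy at most $\En$. The distribution $\partial_tE+\rho u$ does not depend on $x$, and it belongs to $L^2(\R)$ once tested in time. It therefore vanishes. With $h(\rho)=\frac\theta2(\rho^{2\theta}-1)$, so that $h'=p'/\rho$, we obtain
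\begin{equation}\label{eq:energy}
\partial_tE=-\rho u,\qquad
\partial_te+\partial_x\left(\rho u\left(\tfrac12u^2+h\right)\right)=-\mu .
\end{equation}
On bounded sets of states the energy flux is bounded by $Ce$, and $\Pi$ is comparable to $(\rho-1)^2$. Moreover, $\partial_xE\ge-1$ implies $\|E\|_{L^\infty}^3\le3\|E\|_{L^2}^2$. Hence
\begin{equation}\label{eq:E0}
\mu\left(\left]0,+\infty\right[\times\R\right)\le\En,\qquad |E|\le E_*:=(6\En)^{1/3}.
\end{equation}

The \emph{mass coordinate} is $y=x+E$. It satisfies $\partial_xy=\rho$ and $\partial_ty=-\rho u$, and it carries $\rho\,dx$ to $dy$. Bounded functions of $(t,x)$ thus define functions of $(t,y)$ a.e. Let $X=x-y=-E$, and let the measure $\tau$ be the image of $dx$. Testing the equations with $\Phi(t,y(t,x))$, as in~\cite{Wagner}, gives
\begin{equation}\label{eq:Lag}
\partial_tX=u,\qquad\partial_tu+\partial_yp=-X,\qquad
\partial_yX=\tau-dy,\qquad\tau=\frac{dy}\rho+\tau_o .
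\end{equation}
Here $\tau_o\ge0$ is the image of $\one_{\rho=0}\,dx$. These relations also hold under the hypotheses of Proposition~\ref{prop:rigid}.

\begin{proposition}\label{prop:Linfty}
Property (\ref{it:1}) in Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
Let $K\ge K_o$, with $K_o$ large in terms of $\gamma$ and $\En$, and let $d=64E_*/K$. We claim that
\begin{equation}\label{eq:claim}
\begin{array}{l}
\mbox{if } |u|+\rho^\theta\le K\mbox{ for }t\in[t_0,t_0+d],\\[2pt]
\mbox{then } |u|+\rho^\theta\le0.95K\mbox{ for }t\in[t_0+\frac34d,\,t_0+d].
\end{array}
\end{equation}
It suffices to bound $w$. For $n\ge-1$ let
\[
k_n(t)=(0.94-0.02\cdot2^{-n})K+E_*(t-t_0)\in[0.9K,0.95K].
\]
Let $(\eta_j,q_j)$ be the pair generated by $(\xi-k_n(t))_+^j$, for $j=1,2$. These functions are convex and non decreasing in $\xi$, and $k_n'\ge E$. So \eqref{eq:kin} gives $\partial_t\eta_j+\partial_xq_j\le0$. Also,
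\begin{equation}\label{eq:etaj}
\eta_j\le K^j\rho\,\one_{w>k_n}\le CK^{j-2}e .
\end{equation}
Next,
\begin{align}
\eta_1q_2-\eta_2q_1
&=\frac\theta2\iint(\xi-\xi')^2(\xi-k_n)_+(\xi'-k_n)_+\,\chi(\xi)\chi(\xi')\,d\xi\,d\xi'\nonumber\\
&\ge C^{-n-2}K^2\rho^{2+2\theta}\,\one_{w>k_{n+1}} .\label{eq:low}
\end{align}
To see the inequality, restrict $\xi$ and $\xi'$ to $[w-2^{-n}\rho^\theta/200,\,w]$.

We localize with the Lipschitz function $s=t-t_0+8E/K$, which differs from $t-t_0$ by at most $d/8$. If $\xi\ge0.9K$ and $\chi(\xi)>0$, then $u\ge-0.05K$, and hence $a(\xi)\ge K/4$. For such $\xi$,
\[
\partial_ts+a\,\partial_xs=1+\frac8K\left(\rho(a-u)-a\right)
\le-1+\frac8K\rho^{1+\theta}\le\frac8K\rho^{1+2\theta}.
\]
For $n\ge0$, let $s_n=(\frac12-2^{-n-2})d$ and let $Y_n$ be the integral of $\rho^{2+2\theta}$ over
\[
\{t_0<t<t_0+d,\quad s>s_n,\quad w>k_n\}.
\]
Let $\zeta_n$ increase from $0$ to $1$ on $[s_n,s_{n+1}]$, with $\zeta_n'\le C2^nK$. Consider the field $\zeta_n(s)\,\one_{t<t_0+d}\,(\eta_j,q_j)$. The positive part of its divergence has mass at most $C2^nK^jY_n$. Lemma~\ref{lem:int} and \eqref{eq:low} give
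\[
KY_{n+1}\le C^{n+1}(KY_n)^2 .
\]
For $n=-1$, use instead a cutoff in $t$ alone, increasing on $[t_0,t_0+d/8]$. By \eqref{eq:etaj}, the masses are now at most $CK^{j-2}$, so that $KY_0\le CK^{-2}$. For large $K_o$ we conclude that $Y_n\to0$. This proves \eqref{eq:claim}.

Let $M(t)=\sup_x(|u|+\rho^\theta)$, and let $t_0>0$ be a Lebesgue time of $(\rho,\rho u)$ with $M(t_0)\le0.99K$. The same entropies with moving level give $M(t)\le M(t_0)+E_*(t-t_0)\le K$ on $[t_0,t_0+d]$. By \eqref{eq:claim}, we can restart from a time in $[t_0+\frac34d,t_0+d]$, with $K$ replaced by $\max\{0.96K,K_o\}$. The durations $d$ grow geometrically until $K_o$ is reached. Hence $M(t)\le\max\{K_o,C/(t-t_0)\}$, whatever the initial $K$. Let $t_0\to0$.
\end{proof}

\subsection{Operator Splitting}

We prove existence by the fractional step method, as in~\cite{CG1,MN}.

Assume first that the datum is bounded, and fix $s>0$. Between the times $ks$, solve the homogeneous system by Proposition~\ref{prop:cc}(a). Set $E=E_o-\int_0^t\rho u\,dt'$. At each time $ks$, replace $u$ by $u+sE$ where $\rho>0$.

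Let $F^2=\int(\rho u^2+2\Pi)\,dx$ and $G^2=\int E^2dx=\int\rho E^2dx$. A convective step does not increase $F$, a source step increases it by at most $sG$, and $|G'|\le F$. So $F$ and $G$ are bounded for bounded times, uniformly in $s$. The same then holds for $\|E\|_{L^\infty}$, and hence for $|u|+\rho^\theta$. For smooth $g$,
\[
\partial_t\eta_g+\partial_xq_g=-\mu^s_g+\sum_k\left(sE\,\eta_{g'}+O(s^2)\right)\delta_{t=ks},
\]
with $\mu_g^s\ge0$ if $g$ is convex. The right hand side is therefore locally bounded in the sense of measures, and Proposition~\ref{prop:cc}(b) applies as $s\to0$.

By the same bound, $t\mapsto\int\Phi E\eta_{g'}\,dx$ has uniformly bounded variation for each test function $\Phi$. Hence the Riemann sums converge, and the limit satisfies \eqref{eq:ent} up to $t=0$. Then \eqref{eq:energy} gives \textbf{(S2)}.

For a general datum, mollify $(\rho_o-1,\rho_ou_o,E_o)$ at scale $\epsilon$ and multiply it by $1-\epsilon$. The new datum is bounded, and its energy is at most $\En$ by convexity. Propositions~\ref{prop:Linfty} and~\ref{prop:cc}(b) allow us to let $\epsilon\to0$. The datum is attained because $\rho u$, $\rho u^2+p$ and $\rho E$ are bounded in $L^1_{loc}(\R)$, uniformly in $t$ and $\epsilon$.

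\subsection{Consequences of the Hyperbolic Rescaling}

In this paragraph, all solutions are conservative local solutions. A point is \emph{regular} if there is a compact interval $I$ of positive length such that $I\subset\left]z,w\right[$ a.e.\ near that point. The remaining points are \emph{singular} and form a closed set. Lemma~\ref{lem:DG}(a) has two immediate consequences.
\begin{description}
\item[(R1)] If a sequence of solutions converges, a limit of singular points is singular for the limit solution.
\item[(R2)] If $P$ is a Lebesgue point of $(\rho,\rho u)$ and $I\subset\left]z(P),w(P)\right[$ is compact, then $I\subset\left]z,w\right[$ a.e.\ near $P$.
\end{description}
Limits of rescalings as $r\to0$ are conservative solutions on $\R^2$ with $E=0$. We call such solutions \emph{free}.

For a free solution, a level $\xi$ is \emph{good} if $\{w=\xi\}$ and $\{z=\xi\}$ are null sets. All but countably many levels are good. For a good level, \eqref{eq:kin} provides a Lipschitz potential $A_\xi$ with
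\[
\partial_xA_\xi=\chi(\xi),\qquad\partial_tA_\xi=-a(\xi)\chi(\xi).
\]
Since $|\partial_tA_\xi|\le M\partial_xA_\xi$, the function $A_\xi(t,\cdot)$ is non decreasing and its range does not depend on $t$.

\begin{lemma}\label{lem:Liouville}
A free solution with $z\le\alpha<\beta\le w$ a.e., for two constants $\alpha$ and $\beta$, is constant.
\end{lemma}

\begin{proof}
Suppose that $w$ is not constant. Choose good levels with $\operatorname{ess\,inf}w<\xi_1<\xi_2<\operatorname{ess\,sup}w$, and write $A_i$, $\chi_i$ for $A_{\xi_i}$, $\chi(\xi_i)$. Let $\phi\ge0$ be smooth and positive exactly on $\left](\alpha+\beta)/2,\xi_1\right[$. Then $H_\phi>0$ exactly where $w<\xi_1$, and $\nabla A_1=\nabla A_2=0$ a.e.\ on that set. So $F(A_1,A_2)\,(H_\phi,J_\phi)$ is divergence free for every smooth $F$.

Normalize $A_1=A_2=0$ at a point in the support of $H_\phi$. Take $F\ge0$ supported in $\left]-\epsilon,\epsilon\right[^2$ with $F(0,0)>0$. The density $F(A_1,A_2)H_\phi$ is not identically zero, so by finite propagation it is non trivial at a.e.\ time. At such a time, $|A_1|$ and $|A_2|$ are both less than $\epsilon$ at some $x$. Both functions are non decreasing in $x$ and $\epsilon$ is arbitrary. Therefore $A_1A_2\ge0$ on $\R^2$.

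Take a smooth $G\ge0$ with $\int G=1$, compactly supported in the interior of the range of $A_2$ and on one side of $0$. Then $G(A_2)\chi_2$ is a conserved density of mass $1$, compactly supported in $x$. The quantity $\int A_1G(A_2)\chi_2\,dx$ keeps one sign for all $t\in\R$. On the other hand,
\[
\frac d{dt}\int A_1G(A_2)\chi_2\,dx=\theta(\xi_2-\xi_1)\int\chi_1\,G(A_2)\chi_2\,dx .
\]
Where $\chi_2>0$ we have $\chi_1\ge c_\lambda\left((\xi_2-\xi_1)(\xi_1-\alpha)\right)^\lambda$. So the derivative is bounded below by a positive constant, a contradiction.
\end{proof}

\begin{lemma}\label{lem:char}
On the set of regular points, $w$ and $z$ are continuous. If $E$ is continuous and $P=(t,x)$ is regular, there are points $x_s$ such that, as $s\to0+$,
\begin{equation}\label{eq:char}
x_s=x-c_+(P)s+o(s),\qquad w(t-s,x_s)=w(P)-E(P)s+o(s).
\end{equation}
The same holds for $z$, with $c_-$ in place of $c_+$.
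\end{lemma}

\begin{proof}
By Lemma~\ref{lem:Liouville}, a sequence of rescalings at a regular point converges to a constant state with $\rho>0$. By both parts of Lemma~\ref{lem:DG}, $w$ and $z$ converge in $L^\infty(Q_1)$. Their essential oscillation at the point is thus zero, which proves continuity.

Fix $\epsilon>0$. For small $s$, let $S=x-c_+(P)s+[-2\epsilon s,2\epsilon s]$. Let $\Theta$ be smooth, zero on $\left]-\infty,0\right]$ and increasing on $\left[0,+\infty\right[$.

Take $k$ slightly larger than $\max_Sw(t-s,\cdot)$, and set $k(t')=k+(E(P)+\epsilon)(t'-t+s)$. Near $P$, the pair $(\eta,q)$ generated by $\Theta(\xi-k(t'))$ has non positive divergence. By continuity, $|q-c_+(P)\eta|\le\epsilon\eta$ within a distance $O(s)$ of $P$. Finite propagation gives $\eta=0$ near $P$. Hence
\[
w(P)\le\max_Sw(t-s,\cdot)+(E(P)+\epsilon)s .
\]

Now take $k$ slightly smaller than $\min_Sw(t-s,\cdot)$, and set $k(t')=k+(E(P)-\epsilon)(t'-t+s)$. Let $\phi$ be $\Theta(k(t')-\xi)$ times a cutoff that rises from $0$ to $1$ in a small interval around $u(P)$, where $H=0$. The divergence of $(H_\phi,J_\phi)$ is non positive. Since $\phi$ is non increasing on $\left[w,+\infty\right[$, \eqref{eq:J} gives
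\[
|J_\phi-c_+H_\phi|\le(k(t')-w)_+\,H_\phi .
\]
Finite propagation applies again and yields
\[
w(P)\ge\min_Sw(t-s,\cdot)+(E(P)-\epsilon)s .
\]
Since $\epsilon$ is arbitrary, \eqref{eq:char} follows from the intermediate value theorem.
\end{proof}

The next lemma says that nothing flows across a curve of singular points.

\begin{lemma}\label{lem:flux}
If a free solution has a Lipschitz curve $x=\Gamma(t)$ of singular points, then $A_\xi$ is constant along it for all but countably many $\xi$.
\end{lemma}

\begin{proof}
Let $\xi$ be a good level such that the values of $A=A_\xi$ along the curve contain an open interval $\mathcal J$. The set where $A\in\mathcal J$ and $\chi(\xi)>0$ has positive measure. Let $P$ be a Lebesgue point of $(\rho,\rho u)$ in this set. By \textbf{(R2)}, near $P$ the interval $\left]z,w\right[$ contains a fixed neighborhood of $\xi$, and $\partial_xA$ is bounded away from zero.

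Let $\phi_\epsilon$ be a mollifier of width $\epsilon$ centered at $\xi$. Take a smooth $G\ge0$ with $G(A(P))>0$ and with small support. By the monotonicity of $A$, the density $G(A)H_{\phi_\epsilon}$ vanishes on a fixed strip of times around $P$, for all small $\epsilon$. Moreover,
\[
\partial_t\left(G(A)H_{\phi_\epsilon}\right)+\partial_x\left(G(A)J_{\phi_\epsilon}\right)
=G'(A)\,\chi(\xi)\left(J_{\phi_\epsilon}-a(\xi)H_{\phi_\epsilon}\right).
\]
The right hand side vanishes unless $\xi\in\left]z,w\right[$ lies within $\epsilon$ of an endpoint. In that case $\chi(\xi)\le C\epsilon^\lambda$, and $H_{\phi_\epsilon}\le C\epsilon^{-\lambda}$ by Lemma~\ref{lem:holes}. So the right hand side is bounded and tends to zero pointwise.

Finite propagation, forward and backward in time, gives $G(A)H_{\phi_\epsilon}\to0$ in $L^1_{loc}$. Where $\xi\notin[z,w]$ we have $H_{\phi_\epsilon}\ge1$ for small $\epsilon$. Hence $z<\xi<w$ a.e.\ on the open set $\{G(A)>0\}$. This set meets the curve, so it contains an open disc, with rational center and radius, that meets the curve.

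If this happened for uncountably many $\xi$, two different levels would share a disc. All the points of that disc would be regular, a contradiction.
\end{proof}

\subsection{Solutions without Dissipation}

Here $(\rho,u,E)$ is as in Proposition~\ref{prop:rigid}, with bound $M$. On the set of regular points $\rho>0$, and $E$ and $y$ are of class $C^1$.

\begin{lemma}\label{lem:Oleinik}
Assume that all points of
\[
\Delta=\{t_0\le t\le t_1,\ |x-x_0|\le R-2M(t-t_0)\}
\]
are regular. Let $K\ge\max\{1,\sup_\Delta1/\rho\}$ and $k(t)=\coth(t-t_0)$. Then, in $\Delta$,
\begin{equation}\label{eq:Oleinik}
\partial_xw\le k(t)(1+K\rho),\qquad\partial_xz\le k(t)(1+K\rho).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=x+Ky$. Write $[f]=f(t,x')-f(t,x)$ for points of $\Delta$ with $x\le x'$. We have to show that
\[
F=\max\{[w],[z]\}-k[Z]\le0 .
\]
By uniform continuity, $\limsup_{t\to t_0}\max F\le0$. Suppose that $F$ reaches a value $\epsilon>0$, and consider the first time at which it does. There $x<x'$.

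The derivatives of $Z$ in the two characteristic directions are
\[
\Lambda_+=w+\ell(\rho^\theta),\qquad\Lambda_-=z-\ell(\rho^\theta),\qquad
\ell(r)=\theta r\,(1+Kr^{1/\theta})-r .
\]
Note that $\ell'=\theta-1+(1+\theta)K\rho>0$ when $K\rho\ge1$. If $[w]\ge[z]$, then $[\rho^\theta]\ge0$, and so $[\Lambda_+]\ge[w]=k[Z]+\epsilon$. Follow both points backward by \eqref{eq:char}; they remain in $\Delta$. Since $[E]\le[Z]$ and $k'+k^2=1$, we find
\[
0\le[E]-k'[Z]-k[\Lambda_+]\le(1-k'-k^2)[Z]-k\epsilon<0 .
\]
If $[z]\ge[w]$, then $[\Lambda_-]\ge[z]$ and the same contradiction follows.
\end{proof}

The map $(t,u)\mapsto(-t,-u)$ preserves our hypotheses and turns \eqref{eq:Oleinik} into lower bounds. With the equations, this shows that the solution is locally Lipschitz on the regular set. There, $\dot w=E$ along $\dot x=c_+$, and $\dot z=E$ along $\dot x=c_-$.

\begin{lemma}\label{lem:prop}
Let $P_*=(t_*,x_*)$ and $t_0<t_*$. If all the points $(t_0,x)$ with $|x-x_*|\le2M(t_*-t_0)$ are regular, then $P_*$ is regular.
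\end{lemma}

\begin{proof}
Let $\Delta$ be the closed triangle with that base and with apex $P_*$. Suppose that $P_*$ is singular. Replacing it by an earliest singular point of $\Delta$, we may assume that $\Delta'=\Delta\setminus\{P_*\}$ consists of regular points.

Let $K(t)$ be the maximum of $1$ and of $1/\rho$ in $\Delta$ up to time $t<t_*$. By \eqref{eq:Oleinik},
\[
(\partial_t+u\partial_x)\frac1\rho=\frac{\partial_xu}\rho\le2k(t)K(t).
\]
Backward particle paths remain in $\Delta$. By Gr\"onwall's lemma, $K(t)$ stays bounded as $t\to t_*$. Thus, in $\Delta'$ near $P_*$, there are constants with $w-z\ge c_1>0$ and $\partial_xw\le C_1$.

Let $w_*=\liminf w$ and $z^*=\limsup z$ as the point tends to $P_*$ in $\Delta'$, and let $P_n$, $P_n'$ be sequences realizing these limits. Draw the backward $c_+$ characteristic from $P_n$ and the backward $c_-$ characteristic from $P_n'$. Let $x_n$, $x_n'$ be their positions at time $t_*-s$. Along them $\dot y=\pm\theta\rho^{1+\theta}$, so $x_n<x_n'$ for large $n$. Therefore
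\[
c_1\le(w-z)(t_*-s,x_n')\le w(P_n)-z(P_n')+O(s).
\]
Letting $n\to\infty$ and then $s\to0$ gives $w_*>z^*$.

Hence some interval $[\xi_o-\delta,\xi_o+\delta]$ lies in $\left]z,w\right[$ at all points of $\Delta'$ with $t\ge t_*-2s$, for a small $s<\delta/(4M)$. For $|t-t_*|\le s$ let
\[
\phi(t,\xi)=\Theta\left(\delta-M(t-t_*+s)-|\xi-\xi_o|\right),
\]
where $\Theta$ is smooth, zero on $\left]-\infty,0\right]$, increasing on $[0,\delta/4]$ and constant afterwards. Then $\partial_t\phi+E\partial_\xi\phi\le0$ and $|J_\phi|\le MH_\phi$. Also, $H_\phi$ vanishes near the segment $t=t_*-s$, $|x-x_*|\le\frac32Ms$. By finite propagation, $H_\phi=0$ near $P_*$. So $P_*$ is regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
By Lemma~\ref{lem:Oleinik} and its time reversal, it suffices to show that there is no singular point. Suppose that $(0,x_0)$ is singular. Lemma~\ref{lem:prop} gives backward chains of singular points with arbitrarily small steps. In the limit we obtain a Lipschitz curve $x=\Gamma(t)$, $t\le0$, of singular points.

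The momentum equation provides a locally Lipschitz function $\Psi$ on $\{t<0\}$ with
\[
\partial_x\Psi=\rho u,\qquad\partial_t\Psi=-\rho u^2-p+\int_{\Gamma(t)}^x\rho E\,dx' .
\]
We claim that $y$ and $\Psi$ are constant along the curve. Otherwise, one of them has a non zero derivative along the curve at some point. Rescale at that point. A subsequence converges to a free solution, which has a limit curve of singular points by \textbf{(R1)}. The difference quotients of $y$ and $\Psi$ converge locally uniformly to $\int A_\xi\,d\xi$ and $\int\xi A_\xi\,d\xi$, where $A_\xi(0,0)=0$. By Lemma~\ref{lem:flux}, both limits are constant on the limit curve. This contradiction proves the claim.

Say that $y=y_o$ and $\Psi=0$ on the curve. In the variables $(t,y)$ we then have
\begin{equation}\label{eq:Psi}
|\Psi|\le M|y-y_o|,\qquad|\partial_t\Psi+p|\le M|y-y_o| .
\end{equation}
Choose $\omega\in C_c^2(\left]-\infty,0\right[)$ with $\omega\ge0$, $\int\omega=1$ and $\omega''+\omega\ge\omega/2$. A multiple of a translate of $\cos^4(t/4)\one_{|t|\le2\pi}$ will do. Let $\bar p(y)=\int\omega\,p\,dt$.

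By \eqref{eq:Lag}, $\bar p'=-\int(\omega''+\omega)X\,dt$, so $\bar p$ is Lipschitz. By \eqref{eq:Psi}, $\bar p(y_o)=0$. Differentiating again and using Jensen's inequality,
\[
\bar p''=1-\int(\omega''+\omega)\,\tau\,dt
\le1-\frac12\int\frac\omega\rho\,dt
\le1-\frac12\left(\frac{\bar p}\kappa\right)^{-1/\gamma}.
\]
So $\bar p$ is strictly concave near $y_o$, where it has a minimum. This is impossible.
\end{proof}

\subsection{Integral Estimates}

We return to entropy solutions with energy at most $\En$. For $t>1$ they are local solutions, with $M=M(\gamma,\En)$. Let $\beta=\frac12u^2+h(\rho)$. Classical solutions satisfy $\partial_tu+\partial_x\beta=E$. For entropy solutions, this equation holds up to a finite total error.

\begin{proposition}\label{prop:vel}
There are $T_o$ and $C$, depending only on $\gamma$ and $\En$, with the following property. On $\{t>T_o\}$ there exist a set $B$, functions $\tilde u$, $\tilde\beta$ and a measure $\nu$ such that
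\[
\partial_t\tilde u+\partial_x\tilde\beta=E+\nu,\qquad
|B|+\|\nu\|+\|\tilde u\|_{L^\infty}+\|\tilde\beta\|_{L^\infty}\le C .
\]
Outside $B$ we have $\tilde u=u$, $\tilde\beta=\beta$ and $\rho\ge1/C$.
\end{proposition}

\begin{proof}
We claim that there is $\delta=\delta(\gamma,\En)>0$ such that every $P=(t,x)$ with $t\ge T_o:=2+1/\delta$ admits an interval $I\subset[-M,M]$ of length $\delta$ with
\begin{equation}\label{eq:lin}
|B(I)\cap Q_\delta(P)|\le\delta^{-1}\,\mu(Q_{1/\delta}(P)).
\end{equation}
Otherwise the claim fails for $\delta=1/n$, for some solution and some point $P_n$. Then $\mu_n(Q_n(P_n))\le4n^{-3}$. A subsequence of the solutions, translated by $P_n$, converges to a solution as in Proposition~\ref{prop:rigid}. For this limit the origin is regular. Lemma~\ref{lem:DG}(a) then gives a fixed interval $I$ and a fixed $r\le1/2$ such that
\[
|B(I)\cap Q_r(P_n)|\le\mu_n(Q_1(P_n))
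\]
for large $n$. This implies \eqref{eq:lin} with $\delta=1/n$ and a subinterval of $I$, a contradiction.

Cover $\{t\ge T_o\}$ by squares $Q_\delta(P_j)$, with centers in this half plane on a grid of step $\delta$. Let $I_j$ be the corresponding intervals, $\xi_j$ their centers, and $\zeta_j$ a subordinate partition of unity with bounded gradients. Set
\[
B=\bigcup_j\left(B(I_j)\cap Q_\delta(P_j)\right).
\]
By \eqref{eq:lin} and \eqref{eq:E0}, $|B|\le C$. Outside $B$ we have $w-z>\delta$.

Fix an even $\phi\in C_c^\infty(\left]-\delta/2,\delta/2\right[)$ with $\int\phi=1$. Let $g$ be the odd primitive of $\D\phi$, and let $g_j=g(\cdot-\xi_j)$. Consider the connected set of states with $I_j\subset\left]z,w\right[$, that is $|u-\xi_j|<\rho^\theta-\delta/2$. On it, Lemma~\ref{lem:holes} gives
\[
\partial_u\eta_{g_j}=\eta_{g_j'}=1 ,
\]
and $\eta_{g_j}=0$ at $u=\xi_j$ by parity. So $\eta_{g_j}=u-\xi_j$ on this set. An entropy determines its flux up to a constant. Hence $q_{g_j}=\beta-\beta_j$ there, for constants with $|\beta_j|\le C$.

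Define
\[
\tilde u=\sum_j\zeta_j\,(\eta_{g_j}+\xi_j),\qquad
\tilde\beta=\sum_j\zeta_j\,(q_{g_j}+\beta_j).
\]
The derivatives of the $\zeta_j$ sum to zero, so their contribution to $\partial_t\tilde u+\partial_x\tilde\beta$ vanishes outside $B$. By \eqref{eq:kin},
\[
|\partial_t\tilde u+\partial_x\tilde\beta-E|\le C\,(\mu+\one_B).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:Kato}
Property (\ref{it:3}) in Theorem~\ref{thm:main} holds.
\end{theorem}

\begin{proof}
Let $n_t$ be the image of $(\rho-1)^2dx$ under $x\mapsto y(t,x)$. Its mass is at most $C$. Fix two scales $\ell\ge1$ and $L=A\ell$, with $A\ge1$, and set
\[
K=K(T)=\sup_{b\in\R}\frac1L\int_{T_o}^Tn_t([b-L,b+L])\,dt .
\]
This function is continuous in $T$, and $K\le C/L$ for $T\le T_o+2$. Let $T>T_o+2$. \emph{In this proof, the constants do not depend on $\ell$, $A$, $T$, $b$.}

Let $\zeta(t)$ be a cutoff supported in $\left]T_o,T\right[$, equal to $1$ on $[T_o+1,T-1]$, with $\|\zeta\|_{C^2}\le C$. Define
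\[
\omega_o(y)=\frac{e^{-|y-b|/L}}{2L},\qquad
\varphi=\frac{\one_{[-\ell,\ell]}}{2\ell},\qquad
\omega=\omega_o*\varphi .
\]
The weights $\omega$ and $\omega_o$ are comparable, and $\int_{T_o}^T\!\int\omega_o\,dn_t\,dt\le CK$.

\medskip
\emph{Step 1: the virial inequality.} Set
\[
\mathcal P=\rho u-\tilde u,\qquad
\mathcal S=\rho u^2+p-p(1)-\tfrac12E^2-\tilde\beta .
\]
Since $\rho E=E+\partial_x(E^2/2)$, we have $\partial_t\mathcal P+\partial_x\mathcal S=-\nu$. Outside $B$,
\[
\mathcal P=(\rho-1)u,\qquad
\mathcal S-u\mathcal P=W+\tfrac12(u^2-E^2),\qquad
W=\int_1^\rho p'(r)\left(1-\frac1r\right)dr .
\]
Here $W$ is comparable to $(\rho-1)^2$. In particular, $|\mathcal P|+|\mathcal S|\le C(e+\one_B)$.

Test the equation with the bounded function $\zeta(t)^2\int_{-\infty}^{y(t,x)}\omega$. This gives
\[
\iint\zeta^2\omega(y)\,(\mathcal S-u\mathcal P)\,\rho\,dx\,dt\le C .
\]
Since $\rho\ge1/C$ outside $B$ and $|B|\le C$, we obtain
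\begin{equation}\label{eq:virial}
\frac cL\int_{T_o}^Tn_t([b-L,b+L])\,dt\le C-\iint\zeta^2\omega\,(u^2-X^2)\,dy\,dt .
\end{equation}

We split the last term into a mean and a variance. Write $\bar f=\varphi*f$ and $[f](y)=f(y+\alpha)-f(y+\alpha')$, for $|\alpha|,|\alpha'|\le\ell$. Then
\begin{align}
\int\omega\,(u^2-X^2)\,dy&=\int\omega_o\,(\bar u^2-\bar X^2)\,dy\nonumber\\
&\quad+\frac12\iint\varphi(\alpha)\varphi(\alpha')\int\omega_o\left([u]^2-[X]^2\right)dy\,d\alpha\,d\alpha' .\label{eq:split}
\end{align}

\emph{Step 2: small scales.} Let $\sigma=p(1)-p(\rho)$. By \eqref{eq:Lag}, $\partial_t[u]-\partial_y[\sigma]+[X]=0$. Test this equation with $\zeta^2\omega_o$ times a mollification of $[X]$ in $y$, and remove the mollification. The measure $\tau_o\,dt$ has mass at most $|B|$, so it contributes at most $C$. The same bound holds for the term containing $\zeta'$. Hence
\[
\iint\zeta^2\omega_o\left([u]^2-[X]^2\right)
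\ge\iint\zeta^2\omega_o\,[1/\rho]\,[\sigma]+\iint\zeta^2\omega_o'\,[X]\,[\sigma]-C .
\]
The first term on the right is non negative, because $\sigma$ is an increasing function of $1/\rho$.

For the second term, note that $\partial_yX$ is the image of $(1-\rho)\,dx$. The preimage of $[y-\ell,y+\ell]$ has length at most $2\ell+2M$. By the Cauchy--Schwarz inequality,
\[
[X]^2(y)\le C\ell\,n_t([y-\ell,y+\ell]),\qquad\mbox{so that}\qquad
\iint\zeta^2\omega_o[X]^2\le C\ell^2K .
\]
Also $\sigma^2dy\le Cn_t$, so that $\iint\zeta^2\omega_o[\sigma]^2\le CK$. Since $|\omega_o'|=\omega_o/L$,
\begin{equation}\label{eq:small}
\iint\zeta^2\omega_o\left([u]^2-[X]^2\right)dy\,dt\ge-C-C\,\frac KA .
\end{equation}

\emph{Step 3: large scales.} The function $Y=\zeta\bar X$ solves
\[
\partial_t^2Y+Y-\theta^2\partial_y^2Y=\partial_yN+R,
\]
where
\[
N=\zeta\,\varphi*\left(\sigma\,dy-\theta^2\partial_yX\right),\qquad
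R=2\zeta'\bar u+\zeta''\bar X .
\]
The energy bound gives $\int\|R(t)\|_{L^2}\,dt\le C$. The measure $\sigma\,dy-\theta^2\partial_yX$ is the image of $\left(\rho\sigma+\theta^2(\rho-1)\right)dx$. As $p'(1)=\theta^2$, its modulus is at most $Cn_t$. Therefore
\begin{equation}\label{eq:N}
|N|\le C/\ell,\qquad\sup_y\int|N(t,y)|\,dt\le CAK .
\end{equation}

Denote the Fourier transform in time by a hat and the frequency by $s$. For $|s|<1$ let $k=\sqrt{1-s^2}$. Since $\bar u$ and $\bar X$ are bounded, Plancherel's theorem gives, for every $y$,
\begin{align}
\int\zeta^2(\bar u^2-\bar X^2)\,dt
&\ge\int\left((\partial_tY)^2-Y^2\right)dt-C\nonumber\\
&\ge-C-C\int_{-1}^1k^2|\hat Y(s,y)|^2ds .\label{eq:Planch}
\end{align}
At these frequencies the equation is elliptic. As $\hat Y$ is bounded,
\[
\hat Y=G_k'*\hat N+G_k*\hat R,\qquad G_k(y)=\frac{e^{-k|y|/\theta}}{2\theta k}.
\]
We have $\|G_k\|_{L^2}^2\le Ck^{-3}$ and $\|\hat R(s)\|_{L^2}\le C$. By the Cauchy--Schwarz inequality,
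\[
k^2|\hat Y(s,y)|^2\le\frac Ck+C\int k\,e^{-k|y-y'|/\theta}\,|\hat N(s,y')|^2dy' .
\]
The term $C/k$ is integrable in $s$. We integrate the other term separately over two sets of frequencies.

The set where $k\le\ell^{-1/2}$ has measure at most $2/\ell$, and $|\hat N|\le CAK$ by \eqref{eq:N}. It contributes at most $CA^2K^2/\ell$.

Where $k>\ell^{-1/2}$, we bound the kernel by $e^{-|y-y'|/(\theta\sqrt\ell)}$. By \eqref{eq:N}, $\int|\hat N|^2ds\le CAK/\ell$. So this set contributes at most $CAK/\sqrt\ell$.

Inserting these bounds in \eqref{eq:Planch}, we get
\begin{equation}\label{eq:large}
\int\zeta^2(\bar u^2-\bar X^2)\,dt\ge-C-C\,\frac{A^2K^2}\ell .
\end{equation}

\emph{Step 4: conclusion.} Combine \eqref{eq:virial}, \eqref{eq:split}, \eqref{eq:small} and \eqref{eq:large}, and take the supremum over $b$. For some $C_1=C_1(\gamma,\En)\ge1$,
\[
K(T)\le C_1\left(1+\frac{K(T)}A+\frac{A^2K(T)^2}\ell\right).
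\]
Choose $A=4C_1$. Then choose $\ell>8A^2C_1^2$, so large that $K(T_o+2)<2C_1$. The inequality excludes the value $K(T)=2C_1$. By continuity, $K(T)<2C_1$ for all $T$.

Since $|y-x|\le M$ and $\Pi\le C(\rho-1)^2$, this bounds the integral in (\ref{it:3}) over $t>T_o$. The integral over $t\le T_o$ is at most $T_o\En$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Existence, (\ref{it:1}) and (\ref{it:3}) have been proved. Property (\ref{it:2}) follows from Proposition~\ref{prop:vel} for $t>T_o$, and from \textbf{(S2)} for $t\le T_o$.

To prove (\ref{it:5}), extract a convergent subsequence by Proposition~\ref{prop:cc}(b); the fields $E$ converge locally uniformly. The limit is conservative because $\mu$ is finite, and it satisfies $\rho\ge1/C$ by (\ref{it:2}). In particular, $u$ converges as well. By Proposition~\ref{prop:rigid}, the limit is Lipschitz.

Finally, take $x_n=0$. By (\ref{it:3}), every limit has $\rho\equiv1$. Its field does not depend on $x$ and lies in $L^2(\R)$ by Fatou's lemma. Hence $E\equiv0$, and $u=-\partial_tE\equiv0$. It follows that
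\[
\lim_{t\to+\infty}\int_{t-1}^t\int_{-R-1}^{R+1}e\,dx\,dt'=0 .
\]
By \eqref{eq:energy}, a constant times this integral bounds $\int_{-R}^Re(t,x)\,dx$ for a.e.\ $t>2$. By weak continuity in time and the convexity of $e$ in $(\rho,\rho u,E)$, the bound holds for every $t>2$. This proves (\ref{it:4}).
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AMT} F.~Ancona, E.~Marconi, and L.~Talamini. Liouville type theorem and kinetic formulation for $2\times2$ systems of conservation laws. arXiv:2502.12840, 2025.

\bibitem{BLZ} F.~Bouchut, J.~Le~Sommer, and V.~Zeitlin. Frontal geostrophic adjustment and nonlinear wave phenomena in one-dimensional rotating shallow water. Part~2. \emph{J. Fluid Mech.}, 514:35--63, 2004.

\bibitem{Chen} G.~Chen. Optimal time-dependent lower bound on density for classical solutions of 1-D compressible Euler equations. \emph{Indiana Univ. Math. J.}, 66:725--740, 2017.

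\bibitem{CQX} B.~Cheng, P.~Qu, and C.~Xie. Singularity formation and global existence of classical solutions for one-dimensional rotating shallow water system. \emph{SIAM J. Math. Anal.}, 50:2486--2508, 2018.

\bibitem{CG1} R.~M. Colombo and G.~Guerra. Hyperbolic balance laws with a non local source. \emph{Comm. Partial Differential Equations}, 32:1917--1939, 2007.

\bibitem{CG2} R.~M. Colombo and G.~Guerra. Hyperbolic balance laws with a dissipative non local source. \emph{Commun. Pure Appl. Anal.}, 7:1077--1090, 2008.

\bibitem{DiPerna} R.~J. DiPerna. Convergence of the viscosity method for isentropic gas dynamics. \emph{Comm. Math. Phys.}, 91:1--30, 1983.

\bibitem{Getoor} R.~K. Getoor. First passage times for symmetric stable processes in space. \emph{Trans. Amer. Math. Soc.}, 101:75--90, 1961.

\bibitem{Golding} W.~Golding. Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$. \emph{SIAM J. Math. Anal.}, 55, 2023.

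\bibitem{GP} F.~Golse and B.~Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.}, 29:1477--1504, 2013.

\bibitem{GHZ} Y.~Guo, L.~Han, and J.~Zhang. Absence of shocks for one dimensional Euler--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 223:1057--1121, 2017.

\bibitem{HLYY} F.~Huang, T.~Li, H.~Yu, and D.~Yuan. Large time behavior of entropy solutions to one-dimensional unipolar hydrodynamic model for semiconductor devices. arXiv:1711.05870, 2017.

\bibitem{HPY} F.~Huang, R.~Pan, and H.~Yu. Large time behavior of Euler--Poisson system for semiconductor. \emph{Sci. China Ser. A}, 51:965--972, 2008.

\bibitem{KMM} M.~Kowalczyk, Y.~Martel, and C.~Mu\~noz. Nonexistence of small, odd breathers for a class of nonlinear wave equations. \emph{Lett. Math. Phys.}, 107:921--931, 2017.

\bibitem{LPS} P.-L. Lions, B.~Perthame, and P.~E. Souganidis. Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates. \emph{Comm. Pure Appl. Math.}, 49:599--638, 1996.

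\bibitem{LPT} P.-L. Lions, B.~Perthame, and E.~Tadmor. Kinetic formulation of the isentropic gas dynamics and $p$-systems. \emph{Comm. Math. Phys.}, 163:415--431, 1994.

\bibitem{MM} M.~Maeda and T.~Mizumachi. A note on the non-existence of small non-trivial compact solutions for Euler--Poisson equation in 1D. arXiv:2603.19662, 2026.

\bibitem{MN} P.~Marcati and R.~Natalini. Weak solutions to a hydrodynamic model for semiconductors and relaxation to the drift-diffusion equation. \emph{Arch. Rational Mech. Anal.}, 129:129--145, 1995.

\bibitem{PRV} F.~Poupaud, M.~Rascle, and J.-P. Vila. Global solutions to the isothermal Euler--Poisson system with arbitrarily large data. \emph{J. Differential Equations}, 123:93--121, 1995.

\bibitem{Rossby} C.-G. Rossby. On the mutual adjustment of pressure and velocity distributions in certain simple current systems, II. \emph{J. Marine Res.}, 1:239--263, 1938.

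\bibitem{Silvestre} L.~Silvestre. Oscillation properties of scalar conservation laws. \emph{Comm. Pure Appl. Math.}, 72:1321--1348, 2019.

\bibitem{Wagner} D.~H. Wagner. Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions. \emph{J. Differential Equations}, 68:118--136, 1987.

\bibitem{ZMP} V.~Zeitlin, S.~B. Medvedev, and R.~Plougonven. Frontal geostrophic adjustment, slow manifold and nonlinear wave phenomena in one-dimensional rotating shallow water. Part~1. \emph{J. Fluid Mech.}, 481:269--290, 2003.

\end{thebibliography}
}

\end{document}
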